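\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{Def}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cP}{\mathcal P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\La}{\Lambda}
\newcommand{\si}{\sigma}
\newcommand{\de}{\delta}
\newcommand{\ka}{\kappa}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\Res}{Res}

\begin{document}
\title[The Bochner--Krall problem]{The Bochner--Krall problem for Askey--Wilson, Wilson and differential operators}
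\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the orthogonal polynomials that are eigenfunctions of a difference operator of arbitrary order on the Wilson lattice or on the Askey--Wilson lattice. Their orthogonality functional becomes classical after multiplication by a polynomial, and we give a necessary and sufficient condition at the zeros of this polynomial. For differential operators of arbitrary order we show that there are no families besides the known ones. This answers a question of Krall from 1938 and proves a conjecture of Magnus.
\end{abstract}

\maketitle

\section{Introduction}

For $q\to1$ the Askey--Wilson polynomials degenerate to the Jacobi polynomials or to the Wilson polynomials. Groenevelt \cite{Gr} found the degenerate double affine Hecke algebra behind the second limit, starting from an action of the affine Weyl group of rank 1 by difference-reflection operators. The duality of this algebra interchanges the second-order difference equation of the Wilson polynomials with their three-term recurrence relation, and it is the source of the Fourier transforms in \cite{Gr}. One would like to know how special this situation is. Which orthogonal polynomials are also eigenfunctions of an operator in their variable? For operators of order two the answer is given by the theorems of Bochner \cite{Bo}, Leonard \cite{Le}, and Gr\"unbaum and Haine \cite{GH}. In this paper we answer the question for operators of every order, in each of the three settings just mentioned.

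For differential operators the question was raised by Krall \cite{Kr38}, who settled order four \cite{Kr40}. Examples of higher order arise by adding point masses, or their derivatives, at the end points of a Laguerre or Jacobi weight \cite{KK91,KK00,GHH,GY}. Magnus conjectured that a classical weight with masses at the end points is the only possibility for a positive measure; see the survey \cite{EKLW}. The closest earlier results concern measures with compact support \cite{KL,BRS}, or assume that the functional is already a point mass perturbation of a classical one \cite{KLY}. For difference operators, families of higher order were constructed by Haine and Iliev \cite{HI}, Iliev \cite{Il} and Dur\'an \cite{Du15,Du22}, among others. We know of no converse theorem for these beyond order two.

Our first result, Theorem \ref{thm:main}, concerns the Wilson and Askey--Wilson lattices. Let $u$ be a functional whose orthogonal polynomials are eigenfunctions of a difference operator. We show that for some polynomial $\pi$ the functional $\pi u$ is a Wilson, continuous dual Hahn or Askey--Wilson functional. Conversely, among the functionals with this property we determine exactly those for which a difference operator exists. For Wilson parameters $a_1,\dots,a_4$ with $a_i+a_j\notin\Z$ for all $i\le j$, the answer is
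\[
u=\prod_{i=1}^4\prod_{k\in K_i}\big(x^2-(a_i+k)^2\big)\cdot u_{\mathrm{Wilson}},
\]
with finite sets $K_i\subset\Z_{\ge0}$. The theorem also covers all other parameter values, and it shows precisely when continuous families such as those of \cite{HI,Il} occur.

Our second result, Theorem \ref{thm:diff}, concerns differential operators. It assumes neither positivity nor anything about the support. It states that $u$ is classical, or is a Laguerre or Jacobi functional plus derivatives of Dirac masses at end points where the exponent is a non-negative integer. For these families the existence of an operator is quoted from the literature. We do not treat the linear and $q$-linear lattices.

The proofs use the Stieltjes series $S$ of $u$. A difference operator for $u$ forces the affine Weyl group to act on the two-dimensional space spanned by $1$ and $S$ over the rational functions. Each singularity of this action forces zeros on the leading coefficient of the operator, whereas preservation of degrees allows only few zeros. We count the forced zeros exactly, and this single count gives both necessity and sufficiency. First-order equations for $S$ on these lattices go back to Magnus \cite{Ma}, and the transformations $S\mapsto f_1S+f_2$ were studied by Zhedanov \cite{Zh}. The description of singularities of difference equations by lattices is familiar from Arinkin and Borodin \cite{AB}. The idea of studying all operators that have an adjoint is taken from Casper and Yakimov \cite{CY}.

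Section \ref{sec2} introduces the difference operators and the module generated by $S$. In Section \ref{sec3} we study its lattices and count zeros. Section \ref{sec4} contains the classification for difference operators, and Section \ref{sec5}, which can be read independently, the one for differential operators.

\section{Difference operators and the Stieltjes series}\label{sec2}
In this section we translate the problem into a question about a module of dimension two over the affine Weyl group.

\subsection{The affine Weyl group}
We treat two cases at the same time.
\begin{itemize}
\item[(W)] $C=\C$, $\cA=\C[x]$, $y=x^2$, $\ka=2x$.
\item[(AW)] $C=\C^\times$, $\cA=\C[z^{\pm1}]$, $y=z+z^{-1}$, $\ka=z-z^{-1}$. We fix $q^{1/2}\neq0$, with $q$ not a root of unity.
\end{itemize}
In case (AW) we write $C$ additively. Thus $x+j$, $-x$ and $dx$ stand for $q^jz$, $z^{-1}$ and $dz/z$, and the integers of $C$ are the powers of $q$. Let $K$ be the fraction field of $\cA$ and let $\cP=\C[y]$, so that $\cA=\cP\oplus\ka\cP$.

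The affine Weyl group consists of the powers of $T$ and the reflections $\si_j$, $j\in\Z$, where
\[
(Tf)(x)=f(x+1),\qquad (\si_jf)(x)=f(-j-x).
\]
We put $s=\si_0$, $y_j=T^jy$ and $\ka_j=T^{j/2}\ka$. For $i\ne j$ the difference $y_i-y_j$ is a non-zero constant times $\ka_{i+j}$. The zeros of $\ka_j$ are simple, and they are the fixed points of $\si_j$. We call such points \emph{special}. They fill finitely many \emph{orbits} $c+\Z$. The divided difference $\pa_j=\ka_j^{-1}(1-\si_j)$ preserves $\cA$ and satisfies
\begin{equation}\label{eq:Leibniz}
\pa_j(fm)=f\,\pa_jm+(\pa_jf)\,\si_jm=(\pa_jf)\,m+(\si_jf)\,\pa_jm .
\end{equation}

The group also acts on $\widehat K=K\otimes_{\C(y)}\C((y^{-1}))$, which is the product of the completions of $K$ at the points at infinity. We write $f=O(y^k)$ if $f/y^k$ has no pole at these points. On the $s$-invariants $\C((y^{-1}))$ let $\langle f,g\rangle$ be the coefficient of $y^{-1}$ in $fg$. Up to a constant this is $\Res(fg\ka\,dx)$, where $\Res$ is the sum of the residues at infinity. The orthogonal complement of $\cP$ is $\cP$.

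\subsection{Difference operators}
For an operator $L=\sum_{|j|\le r}A_jT^j$ with $A_j\in K$ and $r\geq1$, we define the \emph{symbol}
\[
\sym_rL=A_r\,\ka_0\ka_1\cdots\ka_{2r-1}.
\]
If $G=\sum_kG_kY^k\in K[Y]$, then
\begin{equation}\label{eq:G}
\sum_kG_k\,L(y^km)=\sum_jA_j\,G(y_j)\,T^jm,\qquad m\in\widehat K .
\end{equation}
For $G=\prod_{j\ne r}(Y-y_j)$ the right hand side is a non-zero constant times $(\sym_rL)\,T^rm$.

Let $\cD_r$ be the space of such operators with $L\cP\subset\cP$, and put $\cD_0=\cP$ and $\cD=\bigcup\cD_r$. The \emph{width} of $L$ is the least possible $r$, so a second-order operator has width one. We write $\deg L\le k$ if $Ly^n=O(y^{n+k})$ for all $n\ge0$.

In case (AW), $\deg L\le k$ means that $A_j=O(y^k)$ for all $j$, by a Vandermonde determinant. In case (W) we have
\begin{equation}\label{eq:expand}
Lx^\lambda=\sum_{i\ge0}\binom{\lambda}{i}g_i\,x^{\lambda-i},\qquad g_i=\sum_jj^iA_j .
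\end{equation}
The binomial coefficients are linearly independent polynomials in $\lambda$. So $\deg L\le k$ means that $g_i=O(x^{2k+i})$ for all $i$, or equivalently that $Lx^\lambda=O(x^{\lambda+2k})$ for all $\lambda\in\C$. In both cases the estimate for $Ly^n$ extends to negative $n$.

\begin{lem}\label{lem:D}
{\rm(a)} Elements of $\cD_r$ commute with $s$. Those of degree $\le0$ form a space of dimension $(2r+1)(r+1)$.

{\rm(b)} For $L\in\cD_r$ we have $\sym_rL\in\cA$. If $\deg L\le0$, then $\sym_rL=O(y^{2r})$.

{\rm(c)} The transpose of $L\in\cD_r$ for $\langle\cdot,\cdot\rangle$ is $L^t=\ka^{-1}\sum_jT^{-j}A_j\ka$. It lies in $\cD_r$, has the same degree as $L$, and $\sym_rL^t=\si_r\sym_rL$.
\end{lem}
\begin{proof}
(a) By Vandermonde, the values $L1,\dots,Ly^{2r}$ can be prescribed freely and determine $L$. If they lie in $\cP$, uniqueness gives $sLs=L$. The polynomial $\prod_{|j|\le r}(Y-y_j)$ has coefficients in $\cP$, and the coefficient of $Y^k$ has degree $\le2r+1-k$. By \eqref{eq:G} it gives a recurrence for the $Ly^n$. Hence $L\in\cD_r$, and $\deg L\le0$ exactly when $Ly^k$ has degree $\le k$ for $0\le k\le2r$.

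(b) Take $m=1$ and $G=\prod_{j\ne r}(Y-y_j)$ in \eqref{eq:G}.

(c) The formula follows from the $T$-invariance of $\Res(\,\cdot\,dx)$. The next two claims follow from the definition of the pairing. For the last one use $A_{-r}=sA_r$ and $\si_r\ka_l=-\ka_{2r-l}$.
\end{proof}

\subsection{Krall functionals and classical functionals}
A linear functional $u$ on $\cP$ is \emph{quasi-definite} if there are monic polynomials $P_n$ of degree $n\geq0$ such that $u(P_mP_n)$ vanishes precisely when $m\ne n$. For $\pi\in\cP$ we write $(\pi u)(f)=u(\pi f)$.

\begin{Def}
A quasi-definite $u$ is a \emph{Krall functional} if the $P_n$ are eigenfunctions of an operator $L=\sum A_jT^j\in\cD$ for which the integers $j$ with $A_j\ne0$ generate $\Z$.
\end{Def}
The last requirement only normalizes the step. If these integers generate $g\Z$ with $g>1$, we rescale $x$ or replace $q$ by $q^g$.

For $0\ne\phi\in\cA$ consider the operator on $\cP$
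\[
R_\phi=\ka^{-1}\big(\phi\,T^{1/2}-(s\phi)\,T^{-1/2}\big).
\]
Write the zeros of $\phi$ in $C$, with multiplicities, as $-a_1,\dots,-a_N$. We call the $a_i$ the \emph{parameters} of $\phi$. We say that $\phi$ is \emph{regular} if no non-empty subfamily of the parameters has a non-positive integer as its sum. We say that $\phi$ is \emph{classical} if $N\in\{3,4\}$ in case (W), and if $\phi=\sum_{|i|\le2}\phi_iz^i$ with $(\phi_2,\phi_{-2})\ne(0,0)$ in case (AW).

If $\phi$ is regular and classical, then $R_\phi$ raises the degree of every polynomial by exactly one. So up to a scalar there is one non-zero functional $u_\phi$ with $u_\phi\circ R_\phi=0$. We call it a \emph{classical functional}. The operator $R_\phi$ is the backward shift operator of \cite[\S\S9.1, 9.3, 14.1]{KLS}. Hence the orthogonal polynomials of $u_\phi$ are the Wilson or continuous dual Hahn polynomials in case (W). In case (AW) they are the Askey--Wilson polynomials in base $q$ or $q^{-1}$, with $4-N$ parameters equal to zero. They satisfy a second-order equation, so $u_\phi$ is a Krall functional.

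\subsection{The module generated by the Stieltjes series}
Any $S\in\C((y^{-1}))$ defines a functional $u=\langle\cdot,S\rangle$. Conversely, $u$ determines $S$ modulo $\cP$, and we may take $S=\sum_ku(y^k)y^{-k-1}$. We have
\begin{equation}\label{eq:Pearson}
u\circ R_\phi=0\quad\Longleftrightarrow\quad\pa_1(\phi S)\in\cA .
\end{equation}
Indeed, $T^{-1/2}\pa_1(\phi S)$ is $s$-invariant, and its pairing with $f\in\cP$ is a constant times
\[
\Res\big((T^{1/2}f)\,(1-\si_1)(\phi S)\,dx\big)=2\Res\big((T^{1/2}f)\,\phi S\,dx\big)=\Res\big((R_\phi f)S\ka\,dx\big).
\]

Now let $u$ be quasi-definite. No non-zero polynomial annihilates $u$, so $S\notin K$. We put
\[
\La^+=\cP\oplus\cP S,\qquad \La=\cA\oplus\cA S=\La^+\oplus\ka\La^+,\qquad M=K\oplus KS,
\]
and $F_r=\{E\in\cD_r\mid E\La^+\subset\La^+\}$.

\begin{lem}\label{lem:adjoint}
Let $L,L'\in\cD_r$. Then $u(g\,Lf)=u(f\,L'g)$ for all $f,g\in\cP$ if and only if $L^t(gS)\in(L'g)S+\cP$ for all $g\in\cP$. If $u$ is a Krall functional with operator $L\in\cD_r$, then $L^t\in F_r$ and $TM=M$.
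\end{lem}
\begin{proof}
We have $u(g\,Lf)=\langle f,L^t(gS)\rangle$ and $u(f\,L'g)=\langle f,(L'g)S\rangle$, which gives the first statement. An operator with eigenfunctions $P_n$ satisfies the condition with $L'=L$, so $L^t\in F_r$. Apply \eqref{eq:G} to $L^t$, with $m=S$ and $G=\prod_{i\ne j}(Y-y_i)$. This shows that $T^jM\subset M$ whenever $A_j\ne0$. These $j$ form a symmetric set that generates $\Z$.
\end{proof}

Until the end of Section \ref{sec4} we assume that $TM=M$, and we define $\rho_j\in K^\times$ by $T^jS\in\rho_jS+K$. For $E=\sum B_jT^j$ we put $\bar E=\sum B_j\rho_jT^j$. This is the operator that $E$ induces on $M/K\cong K$. Let $I_r=\sym_rF_r$.

\begin{lem}\label{lem:ideal}
$I_r$ is an ideal of $\cA$, and $I_r=\si_r(\rho_rI_r)$.
\end{lem}
\begin{proof}
$F_r$ is a $\cP$-bimodule. So $I_r$ is stable under multiplication by $y$ and $y_r$, and these generate $\cA$. Let $E\in F_r$. Then $\bar E\in\cD_r$, and by Lemma \ref{lem:adjoint} the operators $E^t$ and $\bar E$ are adjoint with respect to $u$. The same lemma gives $\bar E^t\in F_r$. The map $E\mapsto\bar E^t$ is therefore an involution of $F_r$, and $\sym_r\bar E^t=\si_r(\rho_r\sym_rE)$.
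\end{proof}

\section{Lattices}\label{sec3}
The goal of this section is to compute the codimension of $I_r$ in $\cA$ for large $r$.

\subsection{Limit lattices and the core}
Let $c\in C$, let $\cO=\cO_c\subset K$ be the local ring at $c$, and let $t$ be a uniformizer. A \emph{lattice} at $c$ is a module $v=\cO+\cO S_v$ with $S_v\in M\setminus K$. The lattices contained in $v$ form the chain $\cO+t^iv$, $i\ge0$. Let $\de(v',v)$ be the least $i\ge0$ with $t^iv'\subset v$.

An example is $\La_c=\cO+\cO S$. More generally, let
\[
v_k(c)=\cO+\cO\,T^kS=T^k\La_{c+k}.
\]
We have $v_1(c)=v_0(c)$ for all but finitely many $c$. Hence $v_k(c)$ is equal to a lattice $v_\pm=v_\pm(c)$ for $\pm k\gg0$. These lattices satisfy $Tv_\pm(c+1)=v_\pm(c)$ and $sv_+(c)=v_-(-c)$.

If $c$ is a zero of $\ka_j$, we take $t=\ka_j$ and write $\si=\si_j$, $\pa=\pa_j$. Then $\si v_+=v_-$. We define the \emph{core} at $c$ by
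\[
v^0=\begin{cases}v_+\cap v_-,&c\text{ not special},\\
\{m\in v_+\cap v_-\mid\pa m\in v_+\cap v_-\},&c\text{ special}.\end{cases}
\]
By \eqref{eq:Leibniz} it is a lattice. At a special point it is stable under $\si$ and $\pa$. The \emph{level} of a lattice is $h(v)=\de(v,v^0)-\de(v^0,v)$. Comparing lengths, we find
\begin{equation}\label{eq:level}
\de(v',v)=h(v')-h(v\cap v'),\qquad (v+v')\cap K=t^{\,h(v\cap v')-\min(h(v),h(v'))}\cO .
\end{equation}
We put $d=d(c)=h(v_+)$, so that $d(-c)=h(v_-)$. The function $d$ is constant on orbits and vanishes on all but finitely many of them. Let $N$ be the sum of $d$ over all orbits.

Let $c$ be special. Since $2m=(m+\si m)+t\,\pa m$, the core is $\cO+\cO U$ for some $\si$-invariant $U$. Then $v_+=\cO+\cO t^{-d}(U+p)$ with $p\in\cO$, and after changing $U$ we have $\si p=-p$. If $d\ge2$ then $\ord_cp=1$, since otherwise $t^{-2}U$ would lie in the core. If $d\le1$ we may take $p=t$. So at a special point
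\begin{equation}\label{eq:normal}
v_\pm=\cO+\cO S_\pm,\qquad S_\pm=t^{-d}(U\pm p),\qquad\ord_cp=1 .
\end{equation}

\subsection{Admissible lattices}
For a lattice $v$ we write $\ell_\pm=h(v\cap v_\pm)$.

\begin{Def}\label{def:adm}
A lattice $v$ at $c$ is \emph{admissible} if $h(v)\le\ell_++\ell_-$ and if, in case $c$ is special, either $h(v)\le d$, or $d=1$ and $v=\cO+\cO t^{-2}U$.
\end{Def}
An admissible lattice contains the core. Otherwise $\ell_+=\ell_-<0$, and $h(v)\ge\ell_+>\ell_++\ell_-$. At a non-special point $\min(\ell_+,\ell_-)\le0$. So there $v$ is admissible if and only if $v^0\subset v\subset v_+$ or $v^0\subset v\subset v_-$.

At a special point we need a refinement of $\de$. For $v'=\cO+\cO S'$ let $\mu(v',v)$ be the least $i\ge0$ with
\[
t^iv'\subset v\qquad\text{and}\qquad t^i\,\pa S'\in v+\si v' .
\]
By \eqref{eq:Leibniz} this does not depend on the choice of $S'$. We define the \emph{defect} of $v$ by
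\[
\eps(v)=\begin{cases}\de(v_+,v)+\de(v,v_-)-d,&c\text{ not special},\\
\mu(v_+,v)+\de(v,v_-)-d,&c\text{ special}.\end{cases}
\]

\begin{lem}\label{lem:defect}
We have $\eps(v)\ge0$, with equality if and only if $v$ is admissible. At a special point $\mu(v_+,v_-)=d$.
\end{lem}
\begin{proof}
If $c$ is not special, then $\de(v_+,v_-)=d$, so $\eps(v)\ge0$. By \eqref{eq:level} we have $\eps(v)=h(v)-\ell_+-\ell_-$, which settles this case.

Let $c$ be special. By \eqref{eq:Leibniz}, the conditions $t^iS_+\in v_-$ and $t^i\pa S_+\in v_-$ say that $t^iS_+$ and $\pa(t^iS_+)$ lie in $v_-$. The second element is $\si$-invariant, so this means $t^iS_+\in v^0$. Hence $\mu(v_+,v_-)=d$.

Put $\de=\de(v,v_-)=h(v)-\ell_-$. The definition gives $\mu(v_+,v_-)\le\mu(v_+,v)+\de$, so $\eps(v)\ge0$. Equality holds if and only if
\begin{equation}\label{eq:two}
t^{d-\de}v_+\subset v\qquad\text{and}\qquad t^{d-\de}\pa S_+\in v+v_- .
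\end{equation}
The first condition means $\de\le\ell_+$, that is, $h(v)\le\ell_++\ell_-$. Assume that it holds. Then $\de\le d$, and we distinguish three cases. Note that $\si S_+=(-1)^dS_-$.

Let $\de<d$. Modulo $v_-$ we have
\[
t^{d-\de}\pa S_+\equiv t^{d-\de-1}(S_+-S_-)=2t^{-\de-1}p .
\]
By \eqref{eq:level} this lies in $v+v_-$ if and only if $\de\le\min(h(v),d)-\ell_-$, that is, $h(v)\le d$.

Let $\de=d=0$. Then $v=v^0$, which is admissible and satisfies \eqref{eq:two}.

Let $\de=d\ge1$. Then $v_+\subset v$, so $\ell_-=h(v_+\cap v_-)=1$ and $h(v)=d+1$. Thus $v=\cO+\cO t^{-d-1}(U+g)$ with $g\in p+t^d\cO$, and $(v+v_-)\cap K=t^{1-d}\cO$. For even $d$ the element $\pa S_+=2t^{-d-1}p$ is not in $v+v_-$. For odd $d$ we have $\pa S_+=2t^{-d-1}U\equiv-2t^{-d-1}g$ modulo $v$. This lies in $v+v_-$ exactly when $g\in t^2\cO$, which happens only for $d=1$ and $v=\cO+\cO t^{-2}U$.
\end{proof}

\subsection{The zeros of the symbols}
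\begin{lem}\label{lem:local}
The order $\mu_r(c)$ of the ideal $I_r$ at $c$ is $\mu(v_r(c),\La_c)$ if $c$ is a zero of $\ka_0\cdots\ka_{2r-1}$. At all other points it is $\de(v_r(c),\La_c)$.
\end{lem}
\begin{proof}
Let $\mathcal F$ be the $\cA$-module of all operators $E=\sum_{|j|\le r}B_jT^j$, $B_j\in K$, with $E\La^+\subset\La$. For such $E$ both $E+sEs$ and $\ka^{-1}(E-sEs)$ lie in $F_r$. So $\mathcal F=\cA F_r$, and its symbols form $I_r$. By \eqref{eq:G} the module $\cA\,E\La^+$ is finitely generated for every $E$. So $\mu_r(c)$ is the least order at $c$ of $\sym_rE$, taken over all $E$ with $E\La^+\subset\La_c$.

For such $E$, \eqref{eq:G} gives $(\sym_rE)\,v_r(c)\subset\La_c$. If $c$ is not a zero of $\ka_0\cdots\ka_{2r-1}$, the resulting bound is attained by $E=t^iT^r$.

Suppose that $\ka_{r+j}(c)=0$ with $-r\le j<r$. Then $y_i(c)=y_r(c)$ only for $i=j,r$. So there is a $G\in\cO[Y]$ with $G(y_r)=G(y_j)=1$ and $G(y_i)=0$ for the other $i$. By \eqref{eq:G} the operator $B_rT^r+B_jT^j$ maps $\La^+$ into $\La_c$. On $\La^+$ we have $T^j=\si T^r$. Applying the operator to $1$ and to $S$ gives
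\[
b=B_r+B_j\in\cO,\qquad tB_r\,\pa(T^rS)+b\,\si T^rS\in\La_c .
\]
Since $\sym_rE$ is a unit times $tB_r$, its order is at least $i=\mu(v_r(c),\La_c)$.

Conversely, choose $b\in\cO$ such that $\theta=t^i\pa+b\si$ maps $T^rS$ into $\La_c$. We have $\theta1=b$ and $\theta(fm)=t^i(\pa f)m+(\si f)\theta m$, so $\theta v_r(c)\subset\La_c$. Hence $E=t^{i-1}T^r+(b-t^{i-1})T^j$, which agrees with $\theta T^r$ on $\La^+$, attains the bound.
\end{proof}

Fix a finite set $X=-X\subset C$ that contains the zeros of $\ka_{-1}\ka_0\ka_1$ and meets each orbit in an interval, possibly empty. We take it so large that $\La_c=v_+(c)$ to the right of the interval, $\La_c=v_-(c)$ to its left, and $\La_c=v_+(c)=v_-(c)$ on orbits that miss $X$. Outside $X$ the lattices $\La_c$ are admissible.

\begin{prop}\label{prop:count}
There is an integer $\eps\ge0$ such that $\dim\cA/I_r=Nr+\eps$ for all large $r$. We have $\eps=0$ if and only if every $\La_c$ is admissible.
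\end{prop}
\begin{proof}
Consider an orbit that meets $X$ in $n$ points, and let $r$ be large. There are $r-n$ points $c$ to the left of $X$ with $c+r$ to the right of $X$. In a special orbit they are zeros of $\ka_0\cdots\ka_{2r-1}$. By Lemmas \ref{lem:defect} and \ref{lem:local}, each of these points has $\mu_r(c)=d$. If $c$ and $c+r$ lie on the same side of $X$, then $c$ is not such a zero and $\mu_r(c)=0$. Therefore
\[
\dim\cA/I_r=Nr+\sum_{c\in X}\eps_c,\qquad\eps_c=\mu_r(c)+\mu_r(c-r)-d(c).
\]
Lemma \ref{lem:local} gives $\eps_c=\eps(\La_c)$ if $c$ is not special, and also if $c$ is a zero of $\ka_l$ with $l\ge0$.

The remaining points of $X$ are negatives of points of the latter kind. By Lemma \ref{lem:ideal},
\[
\mu_r(c-r)=\mu_r(-c)+\ord_{-c}\rho_r=\mu_r(-c)+h(\La_c)-d(-c),
\]
which shows that $\eps_c=\eps_{-c}$. Admissibility is preserved by $s$, so Lemma \ref{lem:defect} finishes the proof.
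\end{proof}

\subsection{A normal form}
\begin{lem}\label{lem:modify}
Let $\La'_c$, $c\in C$, be lattices with $\La'_c=\La_c$ for almost all $c$ and $s\La'_c=\La'_{-c}$. Assume that they are stable under $\pa_0$ at the zeros of $\ka$. Then there is an $s$-invariant $S'\in M$ with $\La'_c=\cO_c+\cO_cS'$ for all $c$. Moreover, there is a $\phi\neq0$ in $\cA$ with $\pa_1(\phi S')\in\cA$, such that $\ord_c\si_1\phi$ is the least $i\ge0$ with $t^i\pa_1S'\in\La'_c$.
\end{lem}
\begin{proof}
The module $\La'=\bigcap_c\La'_c$ is stable under $s$ and $\pa_0$, so it is generated by its $s$-invariants. These form an extension of a free $\cP$-module of rank one by $\cP$. This gives $S'$.

Write $\si_1S'\in\rho S'+K$. Then $\rho\,\si_1\rho=1$, so $\rho=\phi/\si_1\phi$ for some $\phi$ by Hilbert's Theorem 90. After multiplying $\phi$ by a $\si_1$-invariant polynomial, $\phi$ and $\psi=\pa_1(\phi S')$ lie in $\cA$. Choose such a $\phi$ with as few zeros as possible. By \eqref{eq:Leibniz},
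\[
(\si_1\phi)\,\pa_1S'=\psi-(\pa_1\phi)\,S' .
\]
It remains to see that $\si_1\phi$, $\pa_1\phi$ and $\psi$ have no common zero $c$. If they had, the $\si_1$-invariants $\phi+\si_1\phi$, $\pa_1\phi$ and $\psi$ would all be divisible by $y(x+\frac12)-y(c+\frac12)$. We could then divide $\phi$ by this factor.
\end{proof}

\begin{prop}\label{prop:normal}
There are an $s$-invariant $S_0\in M$ and a regular $\phi\in\cA$ such that, for $X$ large enough:

{\rm(a)} $\cO_c+\cO_cS_0$ equals $v^0(c)$ for $c\in X$, and $\La_c$ for $c\notin X$;

{\rm(b)} the functional $u_0=\langle\cdot,S_0\rangle$ is non-zero and $u_0\circ R_\phi=0$;

{\rm(c)} the parameters of $\phi$ are the first points to the right of the intervals of $X$, with multiplicities $d$.
\end{prop}
\begin{proof}
Apply Lemma \ref{lem:modify} to the lattices in (a). Part (b) follows from \eqref{eq:Pearson} and $S_0\notin K$. The fixed points of $\si_1$ lie in $X$, where the core is stable under $\pa_1$. At any other point $\ord_c\si_1\phi=\de(T\La'_{c+1},\La'_c)$. This vanishes unless $c$ is the right end of an interval, where it equals $\de(v_+,v^0)=d$. This proves (c). Lengthening the intervals increases all parameters by positive integers, so we can make $\phi$ regular.
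\end{proof}

\section{The classification for difference operators}\label{sec4}
We now compare Proposition \ref{prop:count} with the restrictions at infinity.

\subsection{Growth at infinity}
Let $\phi$ be as in Proposition \ref{prop:normal}. It has $N$ zeros. If $S_0\in fS+K$, then $\rho_1=(\phi/\si_1\phi)(f/Tf)$. In case (W) this gives $\rho_1=(-1)^N+O(1/x)$. In case (AW) let $\eta$ be the sum of the highest and the lowest exponent of $z$ in $\phi$. Then $z^{-\eta}\rho_1$ is finite and non-zero at $z=0$ and at $z=\infty$. The numbers $N$ and $\eta$ depend only on $M$, since the limit lattices do not change when $S$ is replaced by another invariant generator.

\begin{lem}\label{lem:classical}
If $N\le4$ in case {\rm(W)}, or $N+|\eta|\le4$ in case {\rm(AW)}, then $\phi$ is classical.
\end{lem}
\begin{proof}
The hypothesis says that $\phi=O(y^2)$. Suppose that $\phi$ is not classical, so that $\phi=O(y)$. If $\phi$ is constant, $R_\phi$ lowers the degree of every non-constant polynomial by exactly one. Otherwise $R_\phi y^n=c_ny^n+\cdots$. In case (W), $c_n$ is a non-zero multiple of $1$ or of $n+a_1+a_2$. In case (AW), $c_n=\phi_1q^{n/2}-\phi_{-1}q^{-n/2}$. Since $\phi$ is regular, no $c_n$ vanishes. So $R_\phi$ is surjective, contradicting Proposition \ref{prop:normal}(b).
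\end{proof}

Let $V_r=\{E\in\cD_r\mid\deg E\le0,\ \deg\bar E\le0\}$. If $E\in V_r\cap F_r$, then neither $\bar E$ nor its adjoint $E^t$ raises degrees. So the $P_n$ are eigenfunctions of $\bar E$. Conversely, if $L\in\cD_r$ has the $P_n$ as eigenfunctions, then $L^t\in V_r\cap F_r$.

For $E\in V_r$ both $\sym_rE$ and $\rho_r\sym_rE$ are $O(y^{2r})$. So in case (W) the symbol has degree $\le4r$. In case (AW) its exponents lie in a fixed interval of length $(4-|\eta|)r$.

\begin{lem}\label{lem:growth}
Assume that $\phi$ is classical.

{\rm(a)} The symbols of $V_r$ lie in a fixed space spanned by $Nr+1$ consecutive powers of $x$ or $z$. In case {\rm(W)} these are $1,\dots,x^{Nr}$.

{\rm(b)} $\dim V_r\ge r+1+\frac12Nr(r+1)$.
\end{lem}
\begin{proof}
Let $E=\sum B_jT^j\in\cD_r$ have degree $\le0$. By Lemma \ref{lem:D}(a), part (b) follows if $\deg\bar E\le0$ imposes at most $\frac12(4-N)r(r+1)$ linear conditions on $E$.

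In case (AW) we have $|\eta|=4-N$, which gives (a). The $B_j$ are bounded at $0$ and $\infty$. The condition $\deg\bar E\le0$ says that $B_j$ vanishes to order $j|\eta|$ at one of these two points, for $1\le j\le r$. The conditions for negative $j$ then follow by symmetry. This gives (b).

In case (W) there is a formal series $f=x^\gamma(1+O(1/x))$ with $Tf=(-1)^N\rho_1f$. Then $\bar E=f^{-1}E^\natural f$, where $E^\natural=\sum(-1)^{Nj}B_jT^j$. Hence $\deg\bar E=\deg E^\natural$. For $N=4$ this finishes the proof.

Let $N=3$, and suppose that $\deg E^\natural\le k$ with $k\ge0$. Let $D$ be the largest degree of the $B_j$, and let $\beta_j$ be the coefficient of $x^D$ in $B_j$. By \eqref{eq:expand} the Laurent polynomial $\sum\beta_jw^j$ vanishes to order at least $D$ at $w=1$, and to order at least $D-2k$ at $w=-1$. So $D\le r+k$. For $k=0$ this gives (a). For $k\ge1$, \eqref{eq:expand} shows that the coefficient of $y^{n+k}$ in $E^\natural y^n$ is a polynomial in $n$ of degree $\le D-2k\le r-k$. So lowering the bound on $\deg E^\natural$ from $k$ to $k-1$ costs at most $\max(0,r+1-k)$ conditions. These add up to $\frac12r(r+1)$.
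\end{proof}

\subsection{The main theorem}
\begin{thm}\label{thm:main}
In case {\rm(W)} or {\rm(AW)}, a quasi-definite functional $u$ is a Krall functional if and only if
\begin{itemize}
\item[(i)] $\pi u$ is a classical functional for some polynomial $\pi$, and
\item[(ii)] the lattice $\La_c$ is admissible for every $c\in C$.
\end{itemize}
In that case $\pi$ can be chosen with all its zeros among the points $y(a_i-k)$, $k\ge1$, where the $a_i$ are the parameters of $\pi u$. Moreover, for all but finitely many $r$ the $P_n$ are eigenfunctions of an operator of width exactly $r$.
\end{thm}
By \eqref{eq:Pearson}, condition (i) implies $TM=M$, so condition (ii) makes sense.
\begin{proof}
Let $u$ be a Krall functional with an operator $L$. Then $TM=M$ by Lemma \ref{lem:adjoint}. Replacing $L$ by a power, we may assume that its width $r$ is as large as we like. The symbol of $L^t\in V_r\cap F_r$ is a non-zero element of $I_r$. By Proposition \ref{prop:count} it has at least $Nr+\eps$ zeros. It has at most $4r$ zeros in case (W), and at most $(4-|\eta|)r$ in case (AW). So $\phi$ is classical by Lemma \ref{lem:classical}. Now Lemma \ref{lem:growth}(a) gives $Nr+\eps\le Nr$. Hence $\eps=0$, which is (ii).

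Admissible lattices contain the core, so $S_0\in\La^+$. Thus $u_0=\pi u$ for a polynomial $\pi$, which is (i). If $\pi(y(c))=0$, then $c\in X$ and $\La_c\ne v^0(c)$. This requires $d(c)>0$ or $d(-c)>0$, and the statement on the zeros follows from Proposition \ref{prop:normal}(c).

Conversely, assume (i) and (ii). The functional $\pi u$ is a Krall functional with the same module $M$. By the first part of the proof, $\phi$ is classical. By (ii) we have $\dim\cA/I_j=Nj$ for large $j$. The kernel of $\sym_j$ on $\cD_j$ is $\cD_{j-1}$, and $F_0=\cD_0$. So the codimension of $F_r$ in $\cD_r$ is at most
\[
\sum_{j=1}^r\dim\cA/I_j=\tfrac12Nr(r+1)+O(1).
\]
By Lemma \ref{lem:growth}(b) we get $\dim(V_r\cap F_r)\ge r-O(1)$. For large $r$, Lemma \ref{lem:growth}(a) shows that the symbols of $V_r\cap F_r$ span at most one dimension. So all but finitely many widths occur. A generic linear combination of two operators of consecutive widths shows that $u$ is a Krall functional.
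\end{proof}

\begin{rem}
Condition (ii) is explicit. Let $S_0=\pi S-Q$ with $Q\in\cP$ be as in Proposition \ref{prop:normal}, and let $c\in X$. For large $n$ write $T^{\pm n}S_0$ as a $K$-multiple of $S_0+g_\pm$. The rational functions $g_\pm$ are found by iterating \eqref{eq:Pearson}. Then
\[
h(\La_c)=\ord_c\pi(y),\qquad \ell_\pm=\min\big(\ord_c\pi(y),\ d(\pm c),\ \ord_c(Q-g_\pm)\big).
\]
At a non-special point there are finitely many admissible lattices. At a special point with $d\ge2$ there are one-parameter families, as \eqref{eq:normal} shows. So continuous parameters, apart from those of $\phi$, require two parameters $a_i,a_j$ in the same special orbit.
\end{rem}

\subsection{Non-resonant parameters}
We call $a_1,\dots,a_N$ \emph{non-resonant} if no sum $a_i+a_j$ with $i\le j$ is an integer.

\begin{cor}
Consider the functionals
\begin{equation}\label{eq:generic}
u=\prod_{i=1}^N\prod_{k\in K_i}\big(y-y(a_i+k)\big)\cdot u',
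\end{equation}
where $K_i\subset\Z_{\ge0}$ are finite sets and $u'\circ R_{\phi'}=0$ for a classical $\phi'$ with non-resonant parameters $a_i$. Every quasi-definite functional of this form is a Krall functional. Every Krall functional for which the parameters in Proposition \ref{prop:normal} are non-resonant is of this form.
\end{cor}
\begin{proof}
Let $u$ be a Krall functional with non-resonant parameters. On the orbit of a parameter we have $v_-=v^0$, so $v^0\subset\La_c\subset v_+$. Replace $\La_c$ by $v_+(c)$ at the points of $X$ in these orbits, and by $v_-(c)$ at their negatives. Lemma \ref{lem:modify} gives $S'$ and $\phi'$. As in Proposition \ref{prop:normal}, the parameters of $\phi'$ are the left ends of the intervals, with multiplicities $d$. Since $\phi'$ has the same $N$ and $\eta$ as $\phi$, it is classical. Since $\La\subset\La'$, we have $u=\pi'u'$, where $\pi'$ vanishes only at the modified points and to order at most $d$. This is \eqref{eq:generic}.

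Conversely, let $u$ be given by \eqref{eq:generic}. By \eqref{eq:Pearson}, multiplying $u'$ by $y-y(a_i)$ increases $a_i$ by one. So $\pi u$ is classical, with parameters $a_i+n$, for a polynomial $\pi$ with zeros among the $y(a_i+k)$. Away from the orbits of the $\pm a_i$, the lattices of $u$ are those of $\pi u$, and so they are admissible.

On the orbit of a parameter $\phi'$ has no zeros. So by \eqref{eq:Pearson} the lattices of $u'$ satisfy $\La'_c\subset T\La'_{c+1}$, and the quotient has length equal to the multiplicity of $c+1$ as a parameter. Thus $v^0=v_-\subset\La'_c\subset v_+$, and the level of $\La'_c$ is the number of $i$ with $c\in a_i+\Z_{\ge0}$. The product in \eqref{eq:generic} lowers the level by at most this number. Hence $v^0\subset\La_c\subset v_+$, and Theorem \ref{thm:main} applies.
\end{proof}

\section{The classification for differential operators}\label{sec5}
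In this section $\cP=\C[x]$, $K=\C(x)$ and $\pa=d/dx$. Let $u$ be quasi-definite, and suppose that $LP_n=\lambda_nP_n$ for a differential operator $L=\sum_{k=0}^ra_k\pa^k$ with $r\ge1$ and $a_r\ne0$. Then $a_k$ is a polynomial of degree $\le k$. The eigenvalue $\lambda_n$ is a polynomial in $n$, and it is not constant because $L$ is not a scalar.

\subsection{The module generated by the Stieltjes series}
Let $S=\sum_ku(x^k)x^{-k-1}$, $\La=\cP\oplus\cP S$ and $M=K\oplus KS$. The transpose of $L$ for the residue pairing on $\C((x^{-1}))$ is $E=\sum(-\pa)^ka_k$. Since $L$ is symmetric with respect to $u$,
\[
E(gS)\in(Lg)S+\cP,\qquad g\in\cP .
\]
So $E$ preserves $\La$. Taking $r-1$ commutators with $x$ gives an operator of order one that preserves $\La$. Hence
\[
S'=\omega S+b,\qquad\omega,b\in K,
\]
and $L$ is obtained from $E$ by the substitution $\pa\mapsto\pa+\omega$.

For $c\in\C$ we put $t=x-c$, $\cO=\C[[t]]$, $K_c=\C((t))$ and $M_c=K_c\otimes_KM$. A lattice is a module $\cO+\cO S_v$ with $S_v\in M_c\setminus K_c$.

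\begin{lem}\label{lem:unique}
The only lattice at $c$ that is stable under $E$ is $\La_c=\cO+\cO S$.
\end{lem}
\begin{proof}
Glue a stable lattice at $c$ to $\La$ at the other points. This gives an $E$-stable $\cP$-module $\La'\subset M$ with $\La'\cap K=\cP$. The quotient $(\La+\La')/\La$ is finite-dimensional, so $p(E)\La'\subset\La$ for a polynomial $p\ne0$. Now $\C((x^{-1}))/\cP$ is the dual of $\cP$, and $E$ multiplies the value of a functional at $P_n$ by $\lambda_n$. The subspace $\La/\cP$ consists of the functionals that vanish at almost all $P_n$. Since $p(\lambda_n)\ne0$ for large $n$, we find $\La'\subset\La$.

The image of $\La'$ in $\La/\cP\cong\cP$ is a non-zero $L$-stable ideal. It contains the image of some non-zero polynomial in $L$, and hence it contains $P_n$ for all large $n$. Consecutive $P_n$ are coprime, so $\La'=\La$.
\end{proof}

\subsection{The zeros of the leading coefficient}
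We attach an integer $d=d(c)$ to each $c\in\C$.

Suppose first that $\omega$ has a pole of order $d\ge2$ at $c$, or a pole of order $d=1$ with non-integral residue. Then $\pa-\omega$ is bijective on $K_c$, so there is a $U\in S+K_c$ with $U'=\omega U$.

In all other cases $\omega=f'/f$ for some $f\in K_c$, of order $\gamma\in\Z$. Then there is a $U\in f^{-1}S+K_c$ such that $U'=\varkappa/t$ with $\varkappa\in\C$. If $\varkappa=0$ we put $d=0$. If $\varkappa\ne0$ we put $d=1$ and call $c$ \emph{logarithmic}.

\begin{lem}\label{lem:zeros}
{\rm(a)} If $c$ is not logarithmic, then $\La_c=\cO+\cO U$. If it is, then $\gamma\ge0$.

{\rm(b)} $\ord_ca_r\ge\frac12rd$.

{\rm(c)} If $\omega\sim\omega_0x^k$ at infinity, with $k\ge0$ and $\omega_0\ne0$, then $\deg a_r\le\frac12r(1-k)$.
\end{lem}
\begin{proof}
(a) The operators $E$ and $L$ have polynomial coefficients. So if $c$ is not logarithmic, $E$ preserves $\cO+\cO U$, and Lemma \ref{lem:unique} applies. If $c$ is logarithmic, $E$ preserves the image of $\cO U$ in $M_c/K_c$. For $\gamma<0$ its preimage in $\La_c$ would be a second stable lattice.

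(b) Let $d\ge2$ and $\omega\sim\omega_0t^{-d}$. Give $t$ the weight $1$ and $\pa$ the weight $-d$. The associated graded algebra is commutative, and we write $\xi$ for the class of $\pa$. The part of lowest weight of $E$ is $t^{-j}p(t^d\xi)$, where $p\ne0$, $\deg p\le r$ and $j\ge dr-\ord_ca_r$. That of $L$ is $t^{-j}p(t^d\xi+\omega_0)$. Both operators have regular coefficients, so $p$ vanishes to order at least $j/d$ at $0$ and at $\omega_0$. Hence $2j/d\le r$, and (b) follows.

Let $d=1$. The homogeneous part of lowest degree of $E$ is $t^{-j}p(t\pa)$, where $p\ne0$, $\deg p\le r$ and $j\ge r-\ord_ca_r$. We must show that $2j\le r$, so let $j>0$. If the residue $\gamma$ of $\omega$ is not an integer, then $E$ preserves $\cO$ and $t^\gamma\cO$. So $p$ vanishes at $i$ and $\gamma+i$ for $0\le i<j$, and $2j\le r$.

If $c$ is logarithmic, there is an $n$ such that $t^nE^mt^n$ preserves $\cO+\cO U$ for all $m$. The part of lowest degree of this operator is $t^{2n-mj}p_m(t\pa)$, with $p_m\ne0$ and $\deg p_m\le mr$. Since
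\[
p_m(t\pa)(t^iU)=t^i\big(p_m(i)U+\varkappa\,p_m'(i)\big),
\]
the polynomial $p_m$ has a double zero at each integer $i$ with $0\le i<mj-2n$. So $2(mj-2n)\le mr$, and we let $m\to\infty$.

(c) Give $x$ the weight $1$ and $\pa$ the weight $k$. The parts of highest weight of $E$ and $L$ are $x^jp(x^{-k}\xi)$ and $x^jp(x^{-k}\xi+\omega_0)$, with $j\ge\deg a_r+kr$. In both operators the coefficient of $\pa^i$ has degree $\le i$. So $p$ vanishes to order at least $j/(k+1)$ at $0$ and at $\omega_0$. Hence $2j\le(k+1)r$.
\end{proof}

\subsection{Krall's problem}
Below a weight stands for its moment functional, continued analytically in the exponents. By $\nu_c$ we denote a finite linear combination of the functionals $f\mapsto f^{(j)}(c)$, $j\ge0$.

\begin{thm}\label{thm:diff}
Let $u$ be a quasi-definite functional whose orthogonal polynomials are eigenfunctions of a differential operator of positive order. Up to a scalar and an affine change of variable, $u$ is one of the following:

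{\rm(a)} a Hermite, Laguerre, Jacobi or Bessel functional;

{\rm(b)} $x^\alpha e^{-x}+\nu_0$, with $\alpha\in\Z_{\ge0}$;

{\rm(c)} $(1-x)^\alpha(1+x)^\beta+\nu_1+\nu_{-1}$, with $\alpha\in\Z_{\ge0}$ and $\beta\notin\Z_{<0}$, where $\nu_{-1}=0$ unless $\beta\in\Z_{\ge0}$.
\end{thm}
\begin{proof}
Let $\phi=\prod_c(x-c)^{d(c)}$. By Lemma \ref{lem:zeros}(b) and $\deg a_r\le r$ we have $\deg\phi\le2$. Where $d=0$, Lemma \ref{lem:zeros}(a) shows that $\omega$ is regular. So $\phi\omega$ is a polynomial. It has degree $\le1$: this is clear if $\omega=O(1/x)$, and otherwise it follows from Lemma \ref{lem:zeros}(b) and (c).

At a point that is not logarithmic, $\La_c=\cO+\cO U$ is stable under $\phi\pa$, so $\phi b$ is regular there. At a logarithmic point $S=fU+g$ with $f\in\cO$ and $g\in K_c$. The principal part of $g$ is the Stieltjes series of a functional $\nu_c$. Subtract these principal parts from $S$. The result $\widetilde S\notin K$ satisfies $\phi\widetilde S'-\phi\omega\widetilde S\in\cP$. So the non-zero functional $w=u-\sum_c\nu_c$ satisfies
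\begin{equation}\label{eq:Pearson2}
w(\phi p'+\psi p)=0\quad\text{for all }p\in\cP,\qquad\psi=\phi\omega+\phi' .
\end{equation}
Here $\deg\phi\le2$ and $\deg\psi\le1$. The quasi-definite solutions of such an equation are the functionals in (a), see \cite{MBP}. This settles the case without logarithmic points.

If there is a logarithmic point, the zeros of $\phi$ are simple, and we may take $\phi=x$ or $\phi=1-x^2$. For $\phi=x$ we have $\omega=\alpha/x+\omega_0$ with $\alpha\in\Z_{\ge0}$. Here $\omega_0\ne0$, since otherwise \eqref{eq:Pearson2} gives $w=0$. After rescaling, $\omega_0=-1$. For $\phi=1-x^2$ we have $\omega=\alpha/(x-1)+\beta/(x+1)$. We may assume that $1$ is logarithmic, so $\alpha\in\Z_{\ge0}$. Either $-1$ is logarithmic and $\beta\in\Z_{\ge0}$, or $\beta\notin\Z$. In all these cases $p\mapsto\phi p'+\psi p$ raises every degree by exactly one. So \eqref{eq:Pearson2} determines $w$ up to a scalar, and we obtain (b) or (c).
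\end{proof}

Differential operators for functionals of type (b) and (c) are constructed in \cite{KK91,KK00,GHH,GY}. For positive measures we arrive at Magnus' conjecture, in the following sharp form.

\begin{cor}
Let $u$ be given by a positive measure on $\R$ with infinite support and finite moments. Its orthogonal polynomials are eigenfunctions of a differential operator of positive order if and only if, up to a scalar and a real affine change of variable, the measure is one of
\[
e^{-x^2}dx,\qquad x^\alpha e^{-x}dx+m_0\de_0,\qquad(1-x)^\alpha(1+x)^\beta dx+m_1\de_1+m_{-1}\de_{-1},
\]
on $\R$, $[0,\infty)$ and $[-1,1]$ respectively. Here $\alpha,\beta>-1$, $\de_c$ is the Dirac mass at $c$, and $m_c\ge0$ vanishes unless the exponent at $c$ is an integer.
\end{cor}
\begin{proof}
The existence of the operators is classical if there are no masses, and is due to J.~and R.~Koekoek \cite{KK91,KK00} otherwise.

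Conversely, suppose that an operator exists. Since $u$ is real, so is $\phi$. For large $n$ the functional $\phi^{2n}u=\phi^{2n}w$ is positive definite and satisfies an equation of the form \eqref{eq:Pearson2}. So it is given by a Hermite, Laguerre or Jacobi weight on the real line, whose end points are the zeros of $\phi$. These moment problems are determinate. Hence our measure is this weight divided by $\phi^{2n}$, plus masses at the zeros of $\phi$. The exponents exceed $-1$ because the measure is finite. So the absolutely continuous part is the solution $w$ of \eqref{eq:Pearson2}, and the masses are the $\nu_c$. These occur only at logarithmic points, where the exponent is an integer.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AB} D. Arinkin, A. Borodin, \emph{Moduli spaces of $d$-connections and difference Painlev\'e equations}, Duke Math. J. \textbf{134} (2006), 515--556.

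\bibitem{BRS} T. Bergkvist, H. Rullg\aa rd, B. Shapiro, \emph{On Bochner--Krall orthogonal polynomial systems}, Math. Scand. \textbf{94} (2004), 148--154.

\bibitem{Bo} S. Bochner, \emph{\"Uber Sturm--Liouvillesche Polynomsysteme}, Math. Z. \textbf{29} (1929), 730--736.

\bibitem{CY} W.R. Casper, M. Yakimov, \emph{The matrix Bochner problem}, Amer. J. Math. \textbf{144} (2022), 1009--1065.

\bibitem{Du15} A.J. Dur\'an, \emph{Constructing bispectral dual Hahn polynomials}, J. Approx. Theory \textbf{189} (2015), 1--28.

\bibitem{Du22} A.J. Dur\'an, \emph{Bispectral dual Hahn polynomials with an arbitrary number of continuous parameters}, J. Approx. Theory \textbf{283} (2022).

\bibitem{EKLW} W.N. Everitt, K.H. Kwon, L.L. Littlejohn, R. Wellman, \emph{Orthogonal polynomial solutions of linear ordinary differential equations}, J. Comput. Appl. Math. \textbf{133} (2001), 85--109.

\bibitem{Gr} W. Groenevelt, \emph{Fourier transforms related to a root system of rank 1}, Transform. Groups \textbf{12} (2007), 77--116; arXiv:math/0511079.

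\bibitem{GH} F.A. Gr\"unbaum, L. Haine, \emph{The $q$-version of a theorem of Bochner}, J. Comput. Appl. Math. \textbf{68} (1996), 103--114.

\bibitem{GHH} F.A. Gr\"unbaum, L. Haine, E. Horozov, \emph{Some functions that generalize the Krall--Laguerre polynomials}, J. Comput. Appl. Math. \textbf{106} (1999), 271--297.

\bibitem{GY} F.A. Gr\"unbaum, M. Yakimov, \emph{Discrete bispectral Darboux transformations from Jacobi operators}, Pacific J. Math. \textbf{204} (2002), 395--431.

\bibitem{HI} L. Haine, P. Iliev, \emph{Askey--Wilson type functions with bound states}, Ramanujan J. \textbf{11} (2006), 285--329.

\bibitem{Il} P. Iliev, \emph{Bispectral extensions of the Askey--Wilson polynomials}, J. Funct. Anal. \textbf{266} (2014), 2294--2318.

\bibitem{KK91} J. Koekoek, R. Koekoek, \emph{On a differential equation for Koornwinder's generalized Laguerre polynomials}, Proc. Amer. Math. Soc. \textbf{112} (1991), 1045--1054.

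\bibitem{KK00} J. Koekoek, R. Koekoek, \emph{Differential equations for generalized Jacobi polynomials}, J. Comput. Appl. Math. \textbf{126} (2000), 1--31.

\bibitem{KLS} R. Koekoek, P.A. Lesky, R.F. Swarttouw, \emph{Hypergeometric Orthogonal Polynomials and Their $q$-Analogues}, Springer, Berlin, 2010.

\bibitem{Kr38} H.L. Krall, \emph{Certain differential equations for Tchebycheff polynomials}, Duke Math. J. \textbf{4} (1938), 705--718.

\bibitem{Kr40} H.L. Krall, \emph{On orthogonal polynomials satisfying a certain fourth order differential equation}, Pennsylvania State College Studies \textbf{6} (1940).

\bibitem{KL} K.H. Kwon, D.W. Lee, \emph{Characterizations of Bochner--Krall orthogonal polynomials of Jacobi type}, Constr. Approx. \textbf{19} (2003), 599--619.

\bibitem{KLY} K.H. Kwon, L.L. Littlejohn, G.J. Yoon, \emph{Orthogonal polynomial solutions of spectral type differential equations: Magnus' conjecture}, J. Approx. Theory \textbf{112} (2001), 189--215.

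\bibitem{Le} D.A. Leonard, \emph{Orthogonal polynomials, duality and association schemes}, SIAM J. Math. Anal. \textbf{13} (1982), 656--663.

\bibitem{Ma} A.P. Magnus, \emph{Special nonuniform lattice (snul) orthogonal polynomials on discrete dense sets of points}, J. Comput. Appl. Math. \textbf{65} (1995), 253--265.

\bibitem{MBP} F. Marcell\'an, A. Branquinho, J. Petronilho, \emph{Classical orthogonal polynomials: a functional approach}, Acta Appl. Math. \textbf{34} (1994), 283--303.

\bibitem{Zh} A. Zhedanov, \emph{Rational spectral transformations and orthogonal polynomials}, J. Comput. Appl. Math. \textbf{85} (1997), 67--86.
\end{thebibliography}
\end{document}
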